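# Gaps of arbitrary shape and charge in a sea of dimers on a 60° angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ciucu and Fischer found the asymptotic correlation of one triangular gap of side two with the corner of a $60^\circ$ angle with zig-zag sides. We find it for any finite number of gaps of any shapes, with odd charges allowed and with no restriction on the rates at which the distances grow. It is asymptotic to the sixth root of the bulk correlation of the gaps and their mirror images, times an explicit constant that depends only on the total charge. We also prove the electrostatic law for arbitrary gaps in the bulk.

## 1. Introduction

The study of monomers in a sea of dimers goes back to Fisher and Stephenson [13]. Ciucu discovered that gaps in lozenge tilings interact like two dimensional electric charges. He proved this for symmetric arrangements of triangles with at most one of odd side [2] and for gaps built from triangles of side two [4], and he conjectured it for all gaps [3]. On the square lattice, he treated collinear gaps [5], and Dubédat [11] settled the case of monomers in arbitrary positions in the plane. For further lozenge tiling cases, see [8] and [14].

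Near a boundary one expects a method of images. This was confirmed for a zig-zag line in [2], and for a single triangle of side two near a free line [9] or in a right angle [6]. The work closest to ours is that of Ciucu and Fischer [7], who confirmed it for a single triangle of side two in a $60^\circ$ angle.

In this paper we establish the method of images in the $60^\circ$ angle for every finite collection of gaps (Theorem 2.1). The proof also gives the bulk law conjectured in [3], with hexagons in place of tori as the exhausting regions. We evaluate the constant attached to a triangle of any side, and determine exactly which gaps have a nonzero constant (Theorem 2.2).

Odd gaps are the main difficulty, because their correlation is not a determinant of bounded size. We reduce all gaps to monomers and then move the monomers one step at a time. The idea of summing the effects of such steps, computed from two-valued discrete holomorphic functions, comes from Dubédat [11] and from Chelkak, Hongler and Izyurov [1]. The contour integrals in Section 6 are modeled on those of Kenyon [17] and Dubédat. Our main tool is a weighted estimate (Proposition 4.2), proved by a rescaling argument of a kind familiar from elliptic equations.

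## 2. Statement of the main results and physical interpretation

Let $\zeta=e^{2\pi i/3}$. For $n=(n_0,n_1,n_2)\in\mathbb Z^3$ put
$$z(n)=\frac{n_0+n_1\zeta+n_2\zeta^2}{\sqrt3},\qquad \chi(n)=\zeta^{\,n_1+2n_2}.$$
The triples with sum $0$ give the vertices of a triangular lattice with unit edges. Those with sums $-1$ and $-2$ give the centers of its unit triangles, which we call *positive* and *negative*, respectively. A negative triangle $v$ is adjacent to $v+e_0$, $v+e_1$ and $v+e_2$, where the $e_j$ are the standard basis vectors.

A *gap* is any finite set of unit triangles, and a *monomer* is a single one. The *charge* $q(O)$ of a gap $O$ is its number of positive triangles minus its number of negative ones. We write $\mathrm M(R)$ for the number of lozenge tilings of $R$.

The triangles with $n_0>n_1>n_2$ form the region $\mathcal A$ with zig-zag sides inscribed in the angle $0\le\arg z\le\pi/3$. The reflections in the sides of the angle generate the group $S_3$, which acts by permuting coordinates. The bumps along the two sides are the positive triangles $b_i=(2i,-i,-i-1)$ and the negative triangles $b_i'=(i,i-1,-2i-1)$, $i\ge1$. For $Q\ge0$ and $N\ge 2Q$ let
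$$D_N^Q=\{n\in\mathcal A:\ n_0\le 2N,\ n_2\ge 2(Q-N)-1\},\qquad O^0_Q=\{b_1,b_3,\dots,b_{2Q-1}\}.$$
The region $D_N^Q$ has charge $Q$, since pairing $v$ with $v+e_1$ leaves over $b_1,\dots,b_N$ and $b'_1,\dots,b'_{N-Q}$. For a gap $O\subset\mathcal A$ of charge $Q$ define
$$\omega_c(O)=\lim_{N\to\infty}\frac{\mathrm M(D_N^Q\setminus O)}{\mathrm M(D_N^Q\setminus O_Q^0)}.\tag{2.1}$$
If the charge is negative, first reflect $O$ in the bisector of the angle, which reverses charges. Up to forced lozenges, $D_N^2$ is the region $D_{N,1}$ of [7], so (2.1) extends the correlation defined there.

Let $H_N$ be the regular hexagon of side $2N+1$ centered at $0$. The *bulk correlation* of a gap of charge $0$ is $\omega(O)=\lim_N \mathrm M(H_N\setminus O)/\mathrm M(H_N)$. For a gap of charge $q\neq0$ set
$$\omega(O)=\lim_{t\to\infty}\Big(|t|^{q^2/2}\,\omega\big(O\cup(t-O)\big)\Big)^{1/2},\tag{2.2}$$
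where $t$ runs over lattice vectors. We will show that all these limits exist.

Given gaps $O_1,\dots,O_m$ with charges $q_j$ and marked points $z_j$, put
$$E=\prod_{j<l}|z_j-z_l|^{q_jq_l/2}.$$
For gaps in $\mathcal A$, let $\widehat E$ be the same product for all $6m$ images under $S_3$. Explicitly,
$$\widehat E^{1/6}=\prod_j\big(3|z_j|^2|z_j^3-\bar z_j^3|\big)^{q_j^2/4}\prod_{j<l}\big|(z_j^3-z_l^3)(z_j^3-\bar z_l^3)\big|^{q_jq_l/2}.\tag{2.3}$$

**Theorem 2.1.** *Let $O_1,\dots,O_m$ be arbitrary gaps, of total charge $\pm Q$ with $Q\ge0$. Translate them in $\mathcal A$ in any way such that their distances from one another and from the sides tend to infinity. Then*
$$\frac{\omega_c(O_1\cup\dots\cup O_m)}{\widehat E^{1/6}}\longrightarrow C_Q\prod_{j=1}^m\omega(O_j),\qquad C_Q=\frac{(2\pi)^{Q/2}}{3^{3Q(Q+1)/4}\prod_{k=0}^{Q-1}(3k+1)!}.\tag{2.4}$$

**Theorem 2.2.** (a) *If arbitrary gaps are translated in the plane so that their mutual distances tend to infinity, then $\omega(O_1\cup\dots\cup O_m)/E\to\prod_j\omega(O_j)$.*

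(b) *A triangular gap $\triangle_k$ of side $k$, of either orientation, has*
$$\omega(\triangle_k)=\frac{3^{k^2/8}}{(2\pi)^{k/2}}\,G\Big(1+\frac k2\Big)^2,$$
*where $G$ is the Barnes function.*

(c) *We have $\omega(O)>0$ if and only if the complement of $O$ in the plane has a lozenge tiling.*

**Remark 1.** Suppose that the complement of each $O_j$ can be tiled. Let $\widehat O$ be the union of the six images of $O=\bigcup O_j$. The two theorems give
$$\omega_c(O)\sim C_Q\,\sqrt[6]{\omega(\widehat O)}.\tag{2.5}$$
If some complement cannot be tiled, both sides are eventually $0$. So the method of images holds without exception, and for neutral systems its constant is $C_0=1$. For a single triangle of side two, $C_2\,\omega(\triangle_2)=1/1944$, and (2.4) is the main theorem of [7].

**Remark 2.** Part (a) is the statement of [3, Conjecture 1] (see also [8, Section 3]), where the correlation is defined using tori. The constants in (b) agree with those appearing in the conditional results of [8].

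## 3. A limit formula for regions with gaps

We treat the plane and the angle together and write $\Lambda$ for either one. Accordingly, $R_N$ is $H_N$ or $D_N^Q$, $\omega_\Lambda$ is $\omega$ or $\omega_c$, and $E_\Lambda$ is $E$ or $\widehat E^{1/6}$. The total charge $Q$ is $0$ in the plane and non-negative in the angle. In the plane, $\widehat O$ means $O$. The Landau symbol is written $\mathcal O$.

For a function $f$ on positive triangles, let $Kf(v)$ be the sum of $f$ over the neighbors of the negative triangle $v$. Given a gap $O$, choose a vertex of each of its triangles. From these vertices draw lattice paths, called *cuts*, which join them in pairs or end on a side of the angle. Form $K_O$ by deleting the rows and columns of $O$ from $K$, and multiplying the entry $(v,u)$ by $-1$ for each cut along the common edge of $v$ and $u$. Another choice of cuts only changes the signs of rows and columns; we call this a *change of gauge*. For large $N$,
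$$\mathrm M(R_N\setminus O)=\big|\det K_O|_{R_N}\big|.\tag{3.1}$$
Indeed, a cycle of length $2l$ in the dual hexagonal lattice encloses a number of triangles congruent to $l-1$ modulo $2$. For a cycle in the superposition of two tilings, this is also the parity of the number of enclosed triangles of $O$, and hence of the number of crossings with cuts. So all tilings contribute with the same sign.

We extend functions on $\mathcal A$ to the plane by $f(gu)=\operatorname{sgn}(g)f(u)$ for $g\in S_3$, with value $0$ on the triangles bisected by a mirror. If the cuts are reflected too, then $K_O$ becomes the restriction of $K_{\widehat O}$ to such antisymmetric functions.

The coupling function is the mean value
$$P(u,v)=\int_{|\alpha_0|=|\alpha_1|=|\alpha_2|=1}\frac{\alpha^{u-v}}{\alpha_0+\alpha_1+\alpha_2},\qquad \alpha^n=\alpha_0^{n_0}\alpha_1^{n_1}\alpha_2^{n_2}.$$
It satisfies $KP=\mathrm{Id}$, and $PKf=f$ for finitely supported $f$. Its asymptotics are well known [16, 17]:
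$$P(u,v)=\frac1\pi\operatorname{Re}\frac{\chi(u-v)}{z(u-v)}+\mathcal O\big(|z(u-v)|^{-2}\big).\tag{3.2}$$
Let $I$ and $I'$ be the open arcs of the unit circle on which $|1+w|<1$ and $|1+w|>1$. Their endpoints are $\zeta$ and $\bar\zeta$.

**Lemma 3.1.** *The inverse of $K$ on $H_N$ converges entrywise to $P$. The inverse of $K$ on $D_N^0$ converges entrywise to $P_c(u,v)=\sum_{g\in S_3}\operatorname{sgn}(g)P(gu,v)$.*

*Proof.* Let $P_N$ be the inverse on $H_N$. The probability that given lozenges $(u_a,v_a)$ occur in a uniformly random tiling of $H_N$ is $\det P_N(u_a,v_b)$ [16], and it is known to converge to $\det P(u_a,v_b)$ [15, 18].

Let $t_0,\dots,t_{2l+1}$ be consecutive triangles in a strip between adjacent lattice lines, with $t_0$ positive. Consider the lozenges $t_0t_1,\ t_2t_3,\dots$. Their determinant is affine in $P_N(t_0,t_{2l+1})$. All its other entries involve closer pairs in the strip, and converge by induction on $l$. Up to sign, the cofactor tends to a Toeplitz determinant with symbol $w/(1+w)$ on $I'$ and $0$ on $I$. This determinant is nonzero because the symbol has real part $1/2$ on $I'$. Hence $P_N\to P$ on pairs in a common strip.

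For any other pair, $u-v$ has a positive coordinate. The equation $KP_N=\mathrm{Id}$ lets us lower that coordinate to $0$, which is the case just treated.

Finally, $D_N^0=H_N\cap\mathcal A$, so the inverse on $D_N^0$ is the antisymmetrization of $P_N$. $\square$

**Lemma 3.2.** *There are functions $f_0,f_1,\dots$ on $\mathcal A$ with*
$$Kf_k=0,\qquad f_k=\mathcal O(|z|^{3k+1}),\qquad f_k(b_i)=\binom{i+k}{3k+1}.$$
*For large $N$, the kernel of $K$ on $D_N^Q$ has a basis converging pointwise to $f_0,\dots,f_{Q-1}$.*

*Proof.* Let $\alpha_0,\alpha_1,\alpha_2$ be the roots of $x^3-tx-1$, and put
$$S(n)=\det(\alpha_a^{n_b})\big/\det(\alpha_a^{2-b}),\qquad 0\le a,b\le2 .$$
This Schur function is a polynomial in $t$. It is antisymmetric in $n$, and $KS=0$ because $\sum\alpha_a=0$. Let $f_k$ be the coefficient of $t^{3k+1}$ in $S$.

At $t=0$ the roots are distinct and of modulus one. Cauchy's estimate on a circle of radius of order $1/|z|$ therefore gives the growth bound. Also, $S(b_i)$ is the coefficient of $y^{3i-1}$ in $1/(1-ty^2-y^3)$, which gives the stated values.

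For an integer $L\geq 1$ define the pointwise finite sum
$$\varphi_L=\sum_k\gamma_k(L)f_k,\qquad \gamma_k(L)=\frac{(3k+1)!}{4^k\,k!\,(L+2)_k\,(\frac32-L)_k},$$
where $(a)_k=a(a+1)\cdots(a+k-1)$. With $l=\lfloor (i-1)/2\rfloor$, the Pfaff–Saalschütz summation gives
$$\varphi_L(b_i)=i\;{}_3F_2\!\left[\begin{matrix}i+1,\ \frac{1-i}2,\ \frac{2-i}2\\ L+2,\ \frac32-L\end{matrix};1\right]=i\,\frac{(L+1-i)_l\,(L+i-l+\frac12)_l}{(L+2)_l\,(L-l-\frac12)_l}$$
(compare [7, Proposition 3.1(b)]). This vanishes for $L<i<2L$.

Every solution of $Kf=0$ satisfies $f(n)=-f(n-e_1+e_0)-f(n-e_1+e_2)$. By induction on $n_1-n_2$, the value $f(n)$ is a linear combination of the $f(b_i)$ with $n_0/2\le i\le-n_2-1$. So for $N-Q<L\le N$, the function $\varphi_L$ vanishes when $n_0=2N+1$ and $n_2\ge2(Q-N)-1$. Its restriction to $D_N^Q$ therefore lies in the kernel.

Each $\gamma_k(L)$ is a rational function of exact order $L^{-2k}$. Take distinct $k_0,\dots,k_{Q-1}$ and form successive differences of the columns of $(\gamma_{k_a}(N-b))_{0\le a,b<Q}$. Its determinant is then seen to have exact order $N^{-2\sum k_a-\binom Q2}$, the leading coefficient being a nonzero multiple of a Vandermonde determinant. By Cramer's rule, for each $k<Q$ the span of these $\varphi_L$ contains a function $f_k+\sum_{l\ge Q}\epsilon_{kl}f_l$ with $\epsilon_{kl}\to0$. These functions are independent on $D_N^Q$ for large $N$, because the matrix $(f_k(b_{2l+1}))_{k,l<Q}$ is unitriangular.

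The inverse of $K$ on $D_N^0$ restricts to a right inverse of $K$ on $D_N^Q$. So the kernel has dimension exactly $Q$. $\square$

Let $O$ and $O'$ have the same charge. Border $K_O$ or $K_{O'}$ by an identity block, and match up the rows and the columns that they do not share. Then $K_{O'}=K_O+\Delta$, where $\Delta$ has finitely many nonzero entries and does not depend on $N$. We suppress the bordering from the notation. Call a function *tame* if it is $\mathcal O(|z|^{3Q-1})$.

**Proposition 3.3.** *Let $O\subset\Lambda$ have charge $Q$. The limit $\omega_\Lambda(O)$ exists. If $K_Of=0$ has no nonzero tame solution, then $\omega_\Lambda(O)>0$, and the inverse of $K_O$ on $R_N$ converges entrywise to a right inverse $P_O$ with tame columns. In that case*
$$\frac{\omega_\Lambda(O')}{\omega_\Lambda(O)}=|\det(\mathrm{Id}+\Delta P_O)|.\tag{3.3}$$
*Moreover,*
$$\omega_c(\{b_{i_1},\dots,b_{i_Q}\})=\left|\det\left(\binom{i_j+k}{3k+1}\right)_{1\le j\le Q,\ 0\le k<Q}\right|.\tag{3.4}$$

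*Proof.* First take $O=O_Q^0$, which is empty if $Q=0$. Start from the right inverse in the preceding proof, and subtract kernel elements from its columns to make them vanish on $O^0_Q$. This gives the inverse of $K_{O^0_Q}$. By Lemmas 3.1 and 3.2 it converges to a matrix $P^0$ with tame columns.

For general $O$, write $K_O=K_{O_Q^0}+\Delta_0$. By (3.1), $\omega_\Lambda(O)=|\det(\mathrm{Id}+\Delta_0P^0)|$, a determinant of fixed size. If it vanishes, a finitely supported null vector $y$ gives the nonzero tame solution $P^0y$. Otherwise the inverses converge to $P^0(\mathrm{Id}+\Delta_0P^0)^{-1}$, and (3.3) follows from (3.1).

Bumps need no cuts. The maximal minors of a surjective matrix are proportional, up to sign, to the complementary minors of a basis of its kernel. This gives (3.4). $\square$

For $Q=2$, formula (3.4) is [7, Proposition 4.1]. Formula (3.3) with $O=\emptyset$ shows that the bulk correlation of neutral gaps is translation invariant.

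## 4. An estimate for widely separated monomers

In this section we work in the plane, with any total charge, and cuts may run to infinity.

**Lemma 4.1.** *Let $X$ be a single monomer of charge $q=\pm1$. If $K_Xf=0$ and $f=\mathcal O(|z|^{q/2-1/4})$, then $f=0$.*

*Proof.* The triangles $u_x=(0,x,-1-x)$ and $v_x=(-1,x,-1-x)$ share the $x$th unit segment of a lattice line. Take $X$ to be $u_0$ or $v_0$, with its cut along the segments $x<0$. Put
$$a_j(x)=f(j,x,-1-j-x),\qquad a=a_0,\qquad \tilde a(x)=-a_{-1}(x)-a_{-1}(x+1),$$
where $f=0$ on $X$. Then $\tilde a(x)=\operatorname{sgn}(x)a(x)$ for $x\ne0$. If $q=1$, also $a(0)=\tilde a(0)=0$.

The distributions $\widehat a_j=\sum_x a_j(x)w^x$ on the unit circle satisfy $\widehat a_{j+1}=-(1+w^{-1})\widehat a_j$ for $j\ne-1$, and they grow at most polynomially in $j$. Testing against smooth functions and letting $j\to\pm\infty$ shows that $\widehat a_j=0$ on $I'$ for $j\ge0$, and $\widehat a_j=0$ on $I$ for $j<0$. Define
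$$A_\pm(w)=\frac{a(0)\pm\tilde a(0)}2+\sum_{\pm x>0}a(x)w^x,$$
holomorphic inside and outside the circle, respectively. Their distributional boundary values satisfy $A_+=-A_-$ on $I'$ and $A_+=A_-$ on $I$. So $A_+$ continues analytically to a two-valued function $A$ that changes sign around $\zeta$ and around $\bar\zeta$. Thus $R=(1+w+w^2)^{q/2}A$ is single-valued.

Near the circle, $|A|\le C\,|1-|w||^{-q/2-3/4}$. Averaging the subharmonic function $\log|A|$ over a disc of radius $|w-\zeta|/2$ gives $|A|\le C|w-\zeta|^{-q/2-3/4}$, and similarly at $\bar\zeta$. Hence $R$ is entire. If $q=1$, it is bounded and $R(0)=0$. If $q=-1$, it vanishes at infinity. So $R=0$ and $a=\tilde a=0$.

The recurrence now gives $a_j=0$ for $j>0$. It also gives $a_j=0$ for $j<0$, because those $\widehat a_j$ vanish near the zero of $1+w^{-1}$. $\square$

Let $X$ be a set of monomers with centers $z_j$ and charges $q_j$, and let $X^*$ be a nonempty subset. Put
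$$\rho=1+\operatorname{dist}(z,X),\quad \rho_*=1+\operatorname{dist}(z,X^*),\quad W=\prod_j(1+|z-z_j|)^{q_j/2},\quad V=W\rho^{-1/2}\rho_*^{1/4}.$$

**Proposition 4.2.** *Given a bound on $|X|$, there are constants $\delta_0$ and $C$ with the following property. If the mutual distances in $X$ are at least $\delta_0$, then every real function $f=\mathcal O(V)$ satisfies*
$$\sup\frac{|f|}V\le C\sup\frac{\rho\,|K_Xf|}V.\tag{4.1}$$

*Proof.* Suppose not. Then there is a sequence of counterexamples in which the mutual distances tend to infinity, the left side of (4.1) is $1$, and the supremum on the right tends to $0$. Choose $u$ with $|f(u)|\ge V(u)/2$, and put $g=f/V(u)$ and $r=\rho(u)$. Note that $\rho_*(z)/\rho_*(u)\le1+|z-z(u)|/r$. We pass to subsequences freely.

If $r$ stays bounded, translate so that the monomer nearest to $u$ is fixed. After a change of gauge, $g$ converges pointwise to a nonzero function that contradicts Lemma 4.1.

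If $r\to\infty$, use the variable $w=(z-z(u))/r$. Each monomer tends either to infinity or to a point $w_j$ with $|w_j|\ge1$, and at least one limit is finite. On compact sets avoiding the $w_j$, we have uniformly $rK_Xg\to0$ and
$$\limsup|g|\le\prod_j|1-w/w_j|^{q_j/2}\,\big(\min_j|w-w_j|\big)^{-1/2}(1+|w|)^{1/4}.\tag{4.2}$$

On a disc in such a set, gauge away the cuts. Take a smooth cutoff $\eta(w)$ equal to $1$ on a smaller disc, and write $\eta g=PK(\eta g)$. Here $K(\eta g)$ is the sum of a term $o(1/r)$ and a term $\mathcal O(1/r)$ supported where $\eta$ is not constant. By (3.2), on compact subsets of the smaller disc $g=\operatorname{Re}(\chi F_r(w))+o(1)$, with $F_r$ holomorphic and uniformly bounded.

Apply Montel's theorem. Since $\chi$ takes all three of its values near every point, the local limits patch together to a two-valued holomorphic function $F$. It satisfies $F(0)\ne0$, and $|F|$ is at most twice the right side of (4.2). Its sign changes are those of $\prod(w-w_j)^{q_j/2}$. The quotient of $F$ by this product is therefore single-valued. It is $\mathcal O(|w-w_j|^{-1/2})$ at each $w_j$ and $\mathcal O(|w|^{-1/4})$ at infinity. Hence it is zero, a contradiction. $\square$

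Call a set of monomers $X\subset\Lambda$ *$\delta$-separated* if the mutual distances in $\widehat X$ are at least $\delta$. From now on the number of monomers is bounded in each argument, implied constants may depend on that bound, and $\delta\ge\delta_0$. We apply (4.1) to $\widehat X$. At infinity $V\asymp|z|^{3Q-1/4}$, so tame functions are $\mathcal O(V)$. By Proposition 3.3, a nonempty $\delta$-separated set $X$ has $\omega_\Lambda(X)>0$, and $P_X$ exists.

## 5. Decoupling of distant gaps

**Proposition 5.1.** *Fix gaps $O_j$ and nonempty sets of monomers $X_j$ with $q(X_j)=q(O_j)$, for $1\le j\le m$. Translate each pair $(O_j,X_j)$ as a whole in $\Lambda$, so that the distances between the pairs tend to infinity and $X=\bigcup X_j$ stays $\delta_0$-separated. In the angle, assume that each pair recedes from both sides, or slides along one side away from the corner, or stays fixed. Then*
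$$\frac{\omega_\Lambda(O_1\cup\dots\cup O_m)}{\omega_\Lambda(X)}\longrightarrow\prod_j\kappa(O_j,X_j).$$
*Here $\kappa(O_j,X_j)$ depends only on the pair and on its position relative to those sides that stay at bounded distance from it.*

In particular, $\kappa(X_j,X_j)=1$, and a pair receding from both sides has the same $\kappa$ as in the plane. For a fixed pair of non-negative charge, the case $m=1$ shows that $\kappa=\omega_c(O_j)/\omega_c(X_j)$.

*Proof.* Let $\widetilde X_j$ consist of $X_j$ and those of its images that stay at bounded distance from it. Choose the gauge so that, on growing neighborhoods of the $j$th pair, the cuts agree with a fixed choice for $\widetilde X_j$. Replacing each $X_j$ by $O_j$ is a local change. So in (3.3) we may take $\Delta=\bigoplus_j\Delta_j$, with fixed blocks $\Delta_j$.

Let $W_j$ be the value of $W$ at a marked point of the $j$th pair. Let $v$ be a negative triangle in a fixed position relative to the $l$th pair. Applying (4.1) with $X^*=\widehat X$ gives
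$$|P_X(u,v)|\le C\,W(u)\rho(u)^{-1/4}/W_l.$$
So near the $j$th pair, the functions $(W_l/W_j)P_X(\cdot,v)$ are locally bounded. Each subsequential limit $f$ is $\mathcal O(|z|^{q(\widetilde X_j)/2-1/4})$.

If $l\ne j$, then $K_{\widetilde X_j}f=0$. If $l=j$, then $K_{\widetilde X_j}f$ is the unit mass at $v$, antisymmetrized in the sides that remain. By (4.1) for $\widetilde X_j$, these conditions determine $f$, and $f=0$ when $l\neq j$.

Thus, after conjugation by the scalars $W_j$, the relevant finite part of $P_X$ converges to a block diagonal matrix $\bigoplus_j P_j$, where $P_j$ depends only on the local data. This conjugation commutes with $\Delta$. The claim follows with $\kappa(O_j,X_j)=|\det(\mathrm{Id}+\Delta_jP_j)|$. $\square$

## 6. Moving one monomer

Draw one cut from the vertex $0$ to infinity. Let $K'$ be $K$ with the resulting signs and nothing deleted, and take a branch of $z^{1/2}$ off the cut.

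**Lemma 6.1.** *There are a real function $h$ and a complex function $h_1$ with $K'h=K'h_1=0$ and*
$$h=\operatorname{Im}(\chi z^{-1/2})+\mathcal O(|z|^{-3/2}),\qquad h_1=\chi z^{1/2}+\mathcal O(|z|^{-1/2}).$$
*On the three positive triangles with vertex $0$, $|h|$ is a nonzero constant and $h_1=izh$.*

*Proof.* Put $\alpha_j=\zeta^j(1-\zeta^j\lambda)$, so that $\sum\alpha_j=0$. Given a positive triangle $n$ and a determination of $\arg z(n)$, choose $j$ with $n_j\ge0$. Then choose $\theta\equiv2\pi j/3\pmod{2\pi}$ with $|\theta-\arg z(n)|<\pi/2$. Integrating from $0$ to $\infty$ along $\arg\lambda=-\theta$, set
$$J_0(n)=\int\alpha^n\lambda^{-1/2}\,d\lambda,\qquad J_1(n)=\int(\alpha^n-\chi(n))\lambda^{-3/2}\,d\lambda.$$
The poles of $\alpha^n$ are the points $\zeta^{-l}$ with $n_l<0$. By Cauchy's theorem the choice of $j$ does not matter. Both integrals change sign when $\arg z$ increases by $2\pi$. Every negative triangle has a non-negative coordinate, so a single ray serves for its three neighbors. Hence $K'J_0=K'J_1=0$.

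Now take $n_j$ maximal, so that $n_j\asymp|z|$ for large $z$. With $t=|\lambda|$, on the ray we have
$$|\alpha^n|=\left(\frac{|1-t|}{\sqrt{1+t+t^2}}\right)^{n_j}\frac1{\sqrt{1+t+t^2}}.$$
So only the two ends of the ray contribute. Near $0$ and $\infty$, respectively,
$$\alpha^n=\chi\,e^{-\sqrt3z\lambda+\mathcal O(|z|t^2)},\qquad \alpha^n=-\lambda^{-1}\bar\chi\,e^{-\sqrt3\bar z/\lambda+\mathcal O(|z|/t^2)}.$$
Laplace's method gives, uniformly in the direction of $z$,
$$J_0=2i\sqrt\pi\,3^{-1/4}\operatorname{Im}(\chi z^{-1/2})+\mathcal O(|z|^{-3/2}),\qquad J_1=-2\sqrt\pi\,3^{1/4}\chi z^{1/2}+\mathcal O(|z|^{-1/2}).$$

For $n=-e_l$, rotate the ray to $\arg\lambda=-\arg z$, where $\alpha^n=\chi/(1+t)$. This gives $J_0=\pi\chi e^{-i\arg z/2}$, which is purely imaginary, and $J_1=-\pi\chi e^{i\arg z/2}$. Since $|z|=1/\sqrt3$ there, we may take
$$h=\frac{3^{1/4}\operatorname{Im}J_0}{2\sqrt\pi},\qquad h_1=-\frac{J_1}{2\sqrt\pi\,3^{1/4}}.\qquad\square$$

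**Proposition 6.2.** *Let $X\subset\Lambda$ be a neutral $\delta$-separated set of monomers, with $\delta$ large, and let $e$ be a unit lattice vector. Translating one monomer by $e$ changes $\log(\omega_\Lambda/E_\Lambda)$ by $\mathcal O(\delta^{-1})$. Translating it by $3e$ changes this quantity by $\mathcal O(\delta^{-7/6})$.*

*Proof.* By reflection in the bisector, we may assume that the monomer $u$ is positive. Let $X'$ be the set obtained by moving it to $u'=u+e$. Start its cut at the common vertex $p$ of $u$ and $u'$. Arrange that this cut is straight near $p$, and that no other cut comes within $\delta/4$ of $p$.

Let $K''$ be $K_X$ with the column $u$ restored. By Proposition 3.3 and Cramer's rule in $R_N$, there is a tame solution of $K''f=0$ with any prescribed value $f(u)\ne0$, and
$$\frac{\omega_\Lambda(X')}{\omega_\Lambda(X)}=\left|\frac{f(u')}{f(u)}\right|.\tag{6.1}$$
We construct an approximation to $f$.

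Let $p_1=p,p_2,\dots$ be the chosen vertices of the monomers of $\widehat X$, viewed as complex numbers. Let $\Phi=\prod(z-p_j)^{q_j/2}$ be the branch that changes sign across the cuts and equals $1$ at infinity. With $w=z-p$,
$$\Phi=\phi\,w^{1/2}\big(1+Aw+\mathcal O(|w|^2/\delta^2)\big),\qquad \phi^2=\prod_{j\ne1}(p-p_j)^{q_j},\qquad A=\sum_{j\ne1}\frac{q_j/2}{p-p_j}.$$
Put $a=1/(\chi(p)\phi)$. In the plane let $F=a\Phi/(z-p)$. In the angle let
$$F=\Phi\cdot\left(\frac{3apz}{z^3-p^3}+\frac{3\bar a\bar pz}{z^3-\bar p^3}\right).$$
In the angle, $F(\zeta z)=\zeta F(z)$ and $F(\bar z)=\overline{F(z)}$, so $\operatorname{Im}(\chi F)$ is antisymmetric. In both cases
$$\chi(p)F=w^{-1/2}\big(1+A'w+\mathcal O(|w|^2/\delta^2)\big),\qquad A'=A+\chi(p)^2B.\tag{6.2}$$
Here $B=0$ in the plane, and $B=\dfrac{\phi}{\bar\phi}\,\dfrac{3|p|^2}{p^3-\bar p^3}$ in the angle. Both $A$ and $B$ are $\mathcal O(1/\delta)$, and they change by $\mathcal O(\delta^{-2})$ when $p$ moves one step.

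Let $r=\delta^{2/3}$. Let $\eta$ be a cutoff with gradient $\mathcal O(1/r)$, equal to $1$ for $|w|\le r$ and to $0$ for $|w|\ge2r$. With $h$ and $h_1$ translated to $p$, define on $\Lambda$
$$\tilde f=\eta\,\big(h+\operatorname{Im}(A'h_1)\big)+(1-\eta)\operatorname{Im}(\chi F),$$
and set $\tilde f=0$ on the positive monomers other than $u$. Take $X^*$ to be the set of images of $u$, or $\{u\}$ in the plane. We claim that
$$|K''\tilde f|\le C\delta^{-7/6}\,\frac{V}{|\phi|\,\rho}.\tag{6.3}$$

For $|w|<r-1$ the left side is zero. For $|w|\asymp r$, Lemma 6.1 and (6.2) show that the two expressions being glued differ by
$$\mathcal O\big(r^{-3/2}+r^{-1/2}\delta^{-1}+r^{3/2}\delta^{-2}\big)=\mathcal O(\delta^{-1}).$$
The cutoff therefore contributes $\mathcal O(\delta^{-5/3})$, while $V/(|\phi|\rho)\asymp r^{-3/4}=\delta^{-1/2}$ there.

It remains to bound $K''\operatorname{Im}(\chi F)$ for $\rho_*\ge r-1$. The rational factor of $F$ is a sum of simple poles with residues of modulus $|a|$, so $|F|\le CW/(|\phi|\rho_*)$. Since $\sum\zeta^j=\sum\zeta^{2j}=0$, the terms of order zero and one in the Taylor expansion of $K''(\chi F)$ cancel. Cauchy's estimate for $F''$ then gives
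$$|K''\operatorname{Im}(\chi F)|\le\frac{CW}{|\phi|\rho_*\rho^2}=C\rho_*^{-5/4}\rho^{-1/2}\,\frac{V}{|\phi|\rho}.$$
At bounded distance from the other monomers, the same bound for $K''\tilde f$ follows directly from the bound on $F$. Either $\rho=\rho_*$ or $\rho_*\ge\delta/2$, so $\rho_*^{-5/4}\rho^{-1/2}=\mathcal O(\delta^{-7/6})$. This proves (6.3).

Normalize $f$ by $f(u)=\tilde f(u)$. Then $f-\tilde f$ is tame and vanishes on all the positive monomers. By (4.1) and (6.3), $f(u')-\tilde f(u')=\mathcal O(\delta^{-7/6})$. At $u$ and $u'$, Lemma 6.1 gives $\tilde f=h\cdot(1+\operatorname{Re}(A'w))$. Hence, by (6.1),
$$\log\frac{\omega_\Lambda(X')}{\omega_\Lambda(X)}=\operatorname{Re}(Ae)+\operatorname{Re}\big(\chi(p)^2Be\big)+\mathcal O(\delta^{-7/6}).$$

The change in $\log E_\Lambda$ is $\operatorname{Re}(Ae)+\mathcal O(\delta^{-2})$; in the angle, the six images contribute equally to $\log\widehat E$. This proves the first claim. Over three consecutive steps $\chi(p)^2$ runs through the three cube roots of unity, so the terms containing $B$ add up to $\mathcal O(\delta^{-2})$. This proves the second claim. $\square$

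## 7. The correlation of monomers

**Proposition 7.1.** *There are positive constants $c$ and $\widetilde C_Q$, with $\widetilde C_0=1$, such that $\delta$-separated sets of monomers $X\subset\Lambda$ of charge $Q$ satisfy*
$$\omega_\Lambda(X)=\widetilde C_Q\,c^{|X|}E_\Lambda(X)\big(1+\mathcal O(\delta^{-1/6})\big).$$

*Proof.* First let $X$ have $l$ monomers of each sign. The unit vector $e=e^{i\pi/6}$ along the bisector is a lattice vector. Number the monomers in increasing order of their coordinate in the direction $e$. Let $X(t)$ be obtained by translating the $j$th monomer by $3jte$, for $t=0,1,2,\dots$. The separation of $X(t)$ is at least a constant times $\delta+t$. By Proposition 6.2, $\log(\omega_\Lambda/E_\Lambda)$ converges along this sequence, and its total change is
$$\mathcal O\Big(\sum_{t\ge0}(\delta+t)^{-7/6}\Big)=\mathcal O(\delta^{-1/6}).$$

The limit does not depend on $X$. Indeed, $X(t)/t$ tends to a configuration of distinct points in the open angle. Any two such configurations can be joined by finitely many moves of one point at a time in lattice directions, avoiding collisions and the sides. After scaling by $t$ and rounding, this joins $X(t)$ to $X'(t)$ by $\mathcal O(t)$ triple steps and $\mathcal O(1)$ single steps, with separation of order $t$. The resulting change is $\mathcal O(t^{-1/6})$, which tends to $0$. Hence
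$$\omega_\Lambda(X)=\gamma_{\Lambda,l}\,E_\Lambda(X)\big(1+\mathcal O(\delta^{-1/6})\big)$$
for some $\gamma_{\Lambda,l}>0$. Let $c^2$ be this constant for $l=1$ in the plane.

Now let $X$ consist of $l$ translates of a fixed pair $X_0$ of opposite monomers at distance $r$. Let the translates recede from each other and from the sides. Proposition 5.1 with all $O_j$ empty gives $\omega_\Lambda(X)\to\omega(X_0)^l$, while $E_\Lambda(X)\to r^{-l/2}$. Letting $r\to\infty$ yields $\gamma_{\Lambda,l}=c^{2l}$. This settles the case $Q=0$.

For $Q>0$, let $X$ and $X'$ be $\delta$-separated sets of charge $Q$. Let a $\delta$-separated set $Y$ of $Q$ negative monomers recede along the bisector. By Proposition 5.1 and the neutral case,
$$\frac{\omega_c(X')}{\omega_c(X)}=\lim_Y\frac{\omega_c(X'\cup Y)}{\omega_c(X\cup Y)}=\frac{c^{|X'|}E_\Lambda(X')}{c^{|X|}E_\Lambda(X)}\big(1+\mathcal O(\delta^{-1/6})\big).$$
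The Cauchy criterion now gives $\widetilde C_Q$, with the stated error. $\square$

## 8. Proofs of Theorems 2.1 and 2.2

**Passage to arbitrary gaps.** Let $O$ be a gap of charge $q$. Choose an $r$-separated set $X_r$ in the plane consisting of $|q|$ monomers with total charge $q$, or of two opposite monomers if $q=0$. Put
$$c_r(O)=\kappa(O,X_r)\,c^{|X_r|}E(X_r).$$
By Proposition 5.1, $\kappa(O,X_r)$ is the limit of $\omega(O\cup Y)/\omega(X_r\cup Y)$ as a well separated set of monomers $Y$ of charge $-q$ recedes. For $r'>r$, Proposition 7.1 then gives $c_r(O)=c_{r'}(O)(1+\mathcal O(r^{-1/6}))$. So $c_r(O)$ converges to a number $c(O)\ge0$. This number is invariant under the symmetries of the lattice.

Now let $O_1,\dots,O_m$ recede from each other and from the sides. Attach such a set $X_{r,j}$ to each $O_j$, and let $X$ be their union. Then
$$\frac{E_\Lambda(X)}{E_\Lambda(O_1,\dots,O_m)}\to\prod_jE(X_{r,j}).$$
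By Propositions 5.1 and 7.1, all limit points of $\omega_\Lambda(\bigcup O_j)/E_\Lambda$ are of the form $\widetilde C_Q\prod_jc_r(O_j)\,(1+\mathcal O(r^{-1/6}))$. Letting $r\to\infty$, we obtain
$$\frac{\omega_\Lambda(O_1\cup\dots\cup O_m)}{E_\Lambda(O_1,\dots,O_m)}\longrightarrow\widetilde C_Q\prod_jc(O_j).\tag{8.1}$$
Apply (8.1) in the plane to a single neutral gap, and to the two gaps $O$ and $t-O$. It follows that the limit (2.2) exists and that $c(O)=\omega(O)$ for every gap $O$.

**Proof of Theorem 2.2(b).** Use the triangles $u_x$ and $v_x$ from the proof of Lemma 4.1. Because of forced lozenges, removing $u_0,\dots,u_{k-1}$ and $v_L,\dots,v_{L+k-1}$ is equivalent to removing two opposite triangles of side $k$. By (8.1), their correlation $\omega_L$ satisfies $L^{k^2/2}\omega_L\to\omega(\triangle_k)^2$. Integrating over $\alpha_0$ in the definition of $P$ gives
$$P(u_x,v_y)=\Pi(x-y),\qquad\Pi(x)=\frac1{2\pi}\int_{2\pi/3}^{4\pi/3}e^{ix\theta}\,d\theta.$$

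If $k$ is even, no cuts are needed, and $\omega_L=|\det(\Pi(L+a-b))_{0\le a,b<k}|$. By Heine's formula this determinant is
$$\frac1{k!\,(2\pi)^k}\int_{[2\pi/3,\,4\pi/3]^k}\prod_ae^{iL\theta_a}\prod_{a<b}4\sin^2\frac{\theta_a-\theta_b}2\,d\theta.$$
Deform each interval into the two half-lines going up from its endpoints. The terms with $j$ variables on the first half-line have order $L^{-j^2-(k-j)^2}$, so $j=k/2$ dominates. The Laguerre integral $\int_{\mathbb R_+^j}\prod_{a<b}(x_a-x_b)^2e^{-\sum x_a}dx=j!\,G(j+1)^2$ then gives
$$\omega_L\sim(2\pi)^{-k}\,3^{k^2/4}\,G(1+k/2)^4\,L^{-k^2/2}.\tag{8.2}$$

If $k$ is odd, place a cut along the segments $k\le x<L$. Expanding in the altered entries gives
$$\omega_L=2^{-k}\left|\det\big(\mathbf 1_{x=y}-2\Pi(x-y)\big)_{0\le x<L,\ k\le y<L+k}\right|.$$
Up to transposition and a constant of modulus one, the symbol of this Toeplitz matrix is $(-w/\zeta)^\beta(-w/\bar\zeta)^\beta$, with $\beta=k/2$ and principal branches. For real non-integral $\beta$, the Fisher–Hartwig theorem ([12]; see [10, Theorem 1.1]) says that the modulus of the $L\times L$ determinant with this symbol is asymptotic to
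$$L^{-2\beta^2}\,|\zeta-\bar\zeta|^{2\beta^2}\,\big(G(1+\beta)G(1-\beta)\big)^2.$$
For odd $k$ we have $|G(1-k/2)|=\pi^{-k/2}G(1+k/2)$, by induction from $G(z+1)=\Gamma(z)G(z)$ and the reflection formula. So (8.2) holds again. $\square$

**Proof of Theorem 2.2(a).** Let $O=\bigcup O_j$ have charge $q$. For $q=0$ the claim is (8.1). Otherwise let $Y$ be a triangle of charge $-q$, at distance $L$ from $O$. By (8.1) for two gaps,
$$\omega(O)\,\omega(Y)=\lim_{L\to\infty}L^{q^2/2}\,\omega(O\cup Y).$$
Now apply (8.1) to the $m+1$ gaps $O_1,\dots,O_m,Y$; this is allowed because (8.1) does not restrict the relative rates. Dividing by $\omega(Y)>0$ gives the claim. $\square$

**Proof of Theorem 2.2(c).** If the complement of $O$ cannot be tiled, then by compactness some finite set of triangles around $O$ cannot be covered by disjoint lozenges avoiding $O$. Any system in which $O$ is far from the other gaps and the sides then has no tilings. In particular $\omega(O)=0$.

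Conversely, fix a tiling of the complement of $O$, and let $q=q(O)$. We use height functions [19]. Orient the edges counterclockwise around positive triangles. The height changes by $-2$ along an edge inside a lozenge, and by $1$ along any other edge. Let $T$ be a triangle of charge $q$ at the origin, and $Y$ a remote triangle of charge $-q$; both are empty if $q=0$.

Consider the annulus between the lattice hexagons of sides $r_0<R$ centered at $0$, where the inner hexagon contains $O$ and $T$. On its universal cover, let $h_1$ be the height function of the fixed tiling. Let $h_2$ be that of a uniformly random tiling of $H_N\setminus(T\cup Y)$, normalized so that $h_2\equiv h_1\pmod 3$. Both have the same period as $\theta=\pm\frac{3q}{2\pi}\arg z$, for the appropriate sign. Fix $r_0$ so large that $\theta$ changes by at most $1/2$ along each edge of the annulus.

By (8.1) and part (b), the limiting probability of a fixed pattern $Z$ of lozenges tends to $\omega(Z)$ as $Z$, $T$ and $Y$ recede from each other. So the number of lozenges crossing $\ell$ consecutive segments of a lattice line has mean tending to $\ell/3$, and its variance tends to a value at most $\ell/3$. The height difference over these segments thus has expected modulus at most $2\sqrt\ell$, once the distances are large.

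Divide the outer hexagon into pieces of length $\ell$. The expected oscillation of $h_2$ in one turn around it is at most $12R/\sqrt\ell+4\ell$. Choose $\ell$ large, and then $R$ a large multiple of $\ell$. For all remote $Y$ and large $N$, with probability at least $1/2$ we can add a multiple of $3$ to $h_2$ so that $|h_2-\theta|\le R/4$ on the outer hexagon.

On this event, prescribe $h=h_1$ on the inner hexagon and $h=h_2$ on the outer one. Let $d$ be the directed graph distance on the cover. Then $h(y)-h(x)\le d(x,y)$ for all boundary vertices $x,y$. For vertices on the same hexagon this holds because $h_1$ and $h_2$ are height functions. For vertices on different hexagons it follows from $d\ge R-r_0$ and $|h(y)-h(x)|\le d/2+R/4+\mathcal O(1)$.

Hence $y\mapsto\min_x\big(h(x)+d(x,y)\big)$ extends $h$. The extension has the same period, and its increments are $1$ or $-2$, so it defines a tiling of the annulus. Use the fixed tiling inside the annulus and the random one outside it. We get a tiling of $H_N\setminus(O\cup Y)$, and this map is at most $C(R)$-to-one. Therefore $\omega(O\cup Y)\ge\omega(T\cup Y)/(2C(R))$. Letting $Y$ recede gives $\omega(O)\ge\omega(T)/(2C(R))>0$. $\square$

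**Proof of Theorem 2.1.** By reflection we may assume that the total charge is $Q\ge0$. In view of (8.1), it remains to show that $\widetilde C_Q=C_Q$.

Pair the bump $b_i$ with a positive monomer near it, at a large fixed distance $r$ from the side. Let $\kappa_r$ be the constant of Proposition 5.1 for this sliding pair, and put $\beta_r=\kappa_r\,c\,(18r)^{1/4}$. By the symmetry of neutral correlations under reflection in the bisector, the mirror image pair at $b_i'$ has the same constant.

Take the bumps $b_{jt}$, $1\le j\le Q$, and let $t\to\infty$. They lie at distances $x_j\sim\sqrt3\,jt$ from the corner. Put $D=\prod_jx_j\prod_{j<l}|x_j^3-x_l^3|$. By (2.3), the paired monomers have $\widehat E^{1/6}\sim(18r)^{Q/4}D$. By (3.4) and the Vandermonde determinant, the correlation of the bumps is asymptotic to
$$D\prod_{k=0}^{Q-1}\frac{3^{-(3k+1)/2}}{(3k+1)!}.$$
Propositions 5.1 and 7.1 therefore give
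$$\widetilde C_Q\,\beta_r^Q=\big(1+\mathcal O(r^{-1/6})\big)\prod_{k=0}^{Q-1}\frac{3^{-(3k+1)/2}}{(3k+1)!}.\tag{8.3}$$

To find $\beta_r$, take the neutral pair of bumps $b_t,b_t'$, whose correlation is $|P_c(b_t,b'_t)|$. We have $\chi(b_t)=\zeta$ and $\chi(b_t')=1$. Their centers are within $\mathcal O(1)$ of $x$ and $x'=xe^{i\pi/3}$, where $x=\sqrt3\,t$. Summing (3.2) over $S_3$ gives
$$P_c(b_t,b_t')\sim\frac1\pi\operatorname{Re}\left[(\zeta-\bar\zeta)\frac{3xx'}{x^3-x'^3}\right]=-\frac9{4\pi x}.$$
By (2.3), the two paired monomers have $\widehat E^{1/6}\sim(18r)^{1/2}/(2x)$. Since $\widetilde C_0=1$, it follows that $\beta_r^2\to9/(2\pi)$ as $r\to\infty$. Substituting in (8.3),
$$\widetilde C_Q=\Big(\frac{2\pi}9\Big)^{Q/2}\prod_{k=0}^{Q-1}\frac{3^{-(3k+1)/2}}{(3k+1)!}=C_Q.\qquad\square$$

## 9. Concluding remarks

By (2.5), the shapes of the gaps affect the correlation in the angle only through their bulk constants. Apart from creating the images, the corner contributes only the factor $C_Q$.

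Several questions remain. We obtained a rate of convergence only for monomers, and the exponent $1/6$ in Proposition 7.1 is presumably not optimal; the exact formulas of [7] suggest a relative error of order $1/\delta$. We have not compared the bulk correlation defined by hexagons with the one defined by tori. Finally, our method relies on determinants, so it does not apply as it stands to the free boundaries of [6] and [9], which lead to Pfaffians.
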